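\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lie}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\dist}{\varrho}
\newcommand{\pr}{\mathbf{h}}
\newcommand{\MH}{Mihlin--H\"ormander}
\newcommand{\CZ}{Calder\'on--Zygmund}
\newcommand{\SU}{\textup{(SU)}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Spectral multipliers for arbitrary sub-Laplacians]{Spectral multipliers for arbitrary sub-Laplacians on Lie groups of exponential growth}
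\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected Lie group such that, for every $X$ in its Lie algebra, the stable and unstable subalgebras of $\ad X$ commute. Groups of polynomial growth, metabelian groups and Heintze groups have this property. We prove a \MH\ theorem, including the weak type $(1,1)$ estimate, for every left-invariant sub-Laplacian on $G$. Conversely, if a simply connected group does not have this property, then the theorem fails, for every order of smoothness, for some sub-Laplacian on its product with a fixed nilpotent group.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group with Lie algebra $\g$. Lebesgue spaces on $G$ are taken with respect to a right Haar measure $\mu$. A \emph{sub-Laplacian} on $G$ is an operator
\[
\Delta=-\sum_{j=1}^q X_j^2,
\]
where $X_1,\dots,X_q$ are left-invariant vector fields that generate $\g$. It is nonnegative and essentially self-adjoint, so every bounded Borel function $F:[0,\infty)\to\CC$ defines an operator $F(\Delta)$ on $L^2(G)$.

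Fix $\psi\in C_c^\infty(1/4,4)$ with $\sum_{j\in\ZZ}\psi(2^j\cdot)=1$ on $(0,\infty)$, and set
\[
\|F\|_{(S)}=\sup|F|+\sup_{t>0}\|F(t\cdot)\psi\|_{H^S(\RR)}.
\]
We say that $\Delta$ \emph{has a \MH\ calculus on $L^p$} if $\|F(\Delta)\|_{p\to p}\le C\|F\|_{(S)}$ for some finite $C$ and $S$. We ask for which groups all sub-Laplacians have such a calculus.

For $X\in\g$, let $\g^+(X)$ and $\g^-(X)$ be the real forms of the sums of the generalized eigenspaces of $\ad X$ whose eigenvalues have positive and negative real part respectively. These are the unstable and the stable subalgebra of $X$. Our answer involves the condition
\begin{equation}\tag{SU}
[\g^+(X),\g^-(X)]=0\qquad\forall X\in\g.
\end{equation}

\begin{teo}\label{thm:main}
Suppose that $G$ satisfies \SU. There exists $S$, depending only on $G$, such that the following hold for every sub-Laplacian $\Delta$ on $G$.
\begin{enumerate}[label=(\roman*)]
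\item If $\|F\|_{(S)}<\infty$, then $F(\Delta)$ is of weak type $(1,1)$ and bounded on $L^p(G)$ for all $p\in(1,\infty)$, with norms controlled by $\|F\|_{(S)}$.
\item If $F$ is supported in $[-4,4]$, then $\sup_{t>0}\|F(t\Delta)\|_{1\to1}\le C\|F\|_{H^S}$.
\end{enumerate}
\end{teo}

Condition \SU\ passes to connected subgroups, quotients and direct products. It holds for groups of polynomial growth, where $\g^\pm(X)=0$. It holds for all metabelian groups, because $\g^\pm(X)\subset[\g,\g]$. It also holds for $N\rtimes\RR$ whenever $N$ is nilpotent and $\RR$ acts through a derivation whose eigenvalues have nonnegative real part, since then one of $\g^\pm(X)$ vanishes. In particular it holds for all Heintze groups, that is, for all Lie groups carrying a left-invariant metric of negative curvature.

The condition cannot be weakened if nilpotent direct factors are to be allowed. Let $\HH^4$ be the product of four copies of the $3$-dimensional Heisenberg group.

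\begin{teo}\label{thm:converse}
Suppose that $G$ is simply connected and does not satisfy \SU. Then some sub-Laplacian on $G\times\HH^4$ has no \MH\ calculus on $L^p$ when $p>1$ is close to $1$. If $G$ is amenable, this is so for all $p\in(1,\infty)\setminus\{2\}$.
\end{teo}

\begin{coro}
A simply connected Lie group $G$ satisfies \SU\ if and only if, for every connected nilpotent Lie group $G_0$, every sub-Laplacian on $G\times G_0$ has a \MH\ calculus on $L^p$ for all $p\in(1,\infty)$.
\end{coro}

For groups of polynomial growth the multiplier theorem is due to Alexopoulos \cite{Al}, after the work of Christ \cite{Ch} and Mauceri and Meda \cite{MM} on stratified groups. In exponential growth two opposite behaviours occur. Christ and M\"uller \cite{CM} found a sub-Laplacian on a solvable group whose $L^p$ multipliers must extend holomorphically near a point of the spectrum, and \cite{LM,HLM} extended this to a large class of groups. On the other hand, a differentiable calculus is known for distinguished operators on Iwasawa $NA$ groups \cite{H93,CGHM}, on certain other solvable groups and their compact extensions \cite{H98,Mu,Gn}, and on some metabelian groups \cite{H00}.

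Scale-invariant conditions near $0$ are harder to handle. Hebisch and Steger \cite{HS} treated the distinguished Laplacian on $\RR^d\rtimes\RR$, and Vallarino \cite{Va} the one on Damek--Ricci spaces. Martini, Ottazzi and Vallarino \cite{MOV}, whose paper is our starting point, treated $-\partial_u^2+e^{2u}\Delta^N$ on $N\rtimes\RR$, where $\Delta^N$ is a homogeneous sub-Laplacian on a stratified group $N$; see also \cite{MP}. These proofs rest on spherical analysis or on an exact formula for the heat kernel, and neither is available for a general sub-Laplacian. To our knowledge Theorem \ref{thm:main} is new already for general sub-Laplacians on the groups of \cite{MOV}, or on the group Sol.

The heart of the proof is the estimate
\begin{equation}\label{eq:goal}
\sup_{t\in2^\ZZ}\|\exp(ise^{-t\Delta})\|_{1\to1}\le C(1+|s|)^M\qquad\forall s\in\RR.
\end{equation}
In Section \ref{s:groups} we show that \SU\ makes $G$ a semidirect product of several commuting homogeneous groups with a group of polynomial growth.

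In Section \ref{s:dixmier} we extend to $G$ Dixmier's polynomial bound \cite{Di} for convolution exponentials of test functions. This gives \eqref{eq:goal} with a polynomial loss in $t+1/t$. The main step, Proposition \ref{prp:nil}, is a quantitative, operator-valued relative of the inversion theorems for singular kernels in \cite{CG,St}. It is proved by induction through the centre.

In Section \ref{s:large} we remove the loss for large $t$. As in the work of Varopoulos \cite{Var}, we condition a random walk on its projection to a quotient group. The conditional laws turn out to multiply almost like the Haar measures of a chain of compact groups: the largest absorbs the others. The same fact gives the $L^1$ regularity of the heat kernel. In Section \ref{s:theorem} we deduce Theorem \ref{thm:main} by means of the \CZ\ theory of \cite{HS,H18}.

Theorem \ref{thm:converse} is proved in Section \ref{s:converse}. From \cite{CM,LM,HLM} we borrow the idea of transferring to representations on $L^p$ spaces. The factor $\HH^4$ is used to move a wave packet back and forth along $\exp(\RR X)$. If $\g^+(X)$ and $\g^-(X)$ do not commute, this squeezes the packet by a superpolynomial factor.

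Two questions are left open. Unlike \cite{HS,MOV,MP}, we make no attempt to find the best order $S$. Nor do we determine for which $G$ the factor $\HH^4$ can be omitted from Theorem \ref{thm:converse}.

The letters $C$ and $c$ denote positive constants, which may change at each occurrence and may appear as exponents; $\lesssim$ and $\sim$ have their usual meaning. The total variation of a measure $\nu$ is $\|\nu\|$, its convolution exponential is $e^{\nu}$, and $\delta_g$ is the unit mass at $g$. Functions on $G$ are identified with measures by means of $\mu$.

\section{Groups satisfying condition \SU}\label{s:groups}

Until the end of Section \ref{s:theorem} we assume \SU. Let $|g|$ be the distance from $g$ to the identity $e$ in a fixed left-invariant Riemannian metric.

\subsection{Structure}

\begin{prop}\label{prp:structure}
We have $G=N\rtimes H$, with $N=N_1\times\dots\times N_m$ and $m\ge0$, where $H$ is connected of polynomial growth and each $N_l$ is a simply connected nilpotent normal subgroup. Moreover
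\begin{equation}\label{eq:action}
\Ad(h)|_{\lie n_l}=e^{\chi_l(h)D_l}\rho_l(h),\qquad\|\rho_l(h)\|\le C(1+|h|)^C\qquad\forall h\in H.
\end{equation}
Here $\chi_l:H\to\RR$ is a nonzero homomorphism, and $D_l$ is a diagonalizable derivation of $\lie n_l$ with eigenvalues in $[1,\infty)$ that commutes with $\Ad(H)$.
\end{prop}
\begin{proof}
Let $\g=\lie r\rtimes\lie s$ be a Levi decomposition. Since $\lie{sl}_2(\RR)$ violates \SU, $\lie s$ is compact; in particular $G$ is amenable. Let $\Sigma$ consist of $0$ and the real parts of the weights of $\lie r$ on $\g_\CC$. These forms vanish on $[\g,\lie r]$, and $\lie r=\lie r^{\lie s}+[\g,\lie r]$, where $\lie r^{\lie s}$ is the centralizer of $\lie s$ in $\lie r$. Hence there is $X\in\lie r^{\lie s}$ at which the elements of $\Sigma+\Sigma$ take distinct values.

Let $\g_\alpha$ be the spectral subspace of $\ad X$ for the eigenvalues with real part $\alpha(X)$. Then $\g=\bigoplus_{\alpha\in\Sigma}\g_\alpha$ and $[\g_\alpha,\g_\beta]\subset\g_{\alpha+\beta}$. The subalgebra $\lie h=\g_0$ contains $\lie s$ and $X$, while $\g_\alpha\subset[\g,\lie r]$ for $\alpha\ne0$. By the choice of $X$, all weights of $\lie h\cap\lie r$ on $\g_\alpha$ have real part $\alpha$.

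If $\alpha,\beta\ne0$ are not positively proportional, then $\alpha(Y)>0>\beta(Y)$ for some $Y\in\lie h\cap\lie r$, and \SU\ gives $[\g_\alpha,\g_\beta]=0$. On each open ray that meets $\Sigma$, let $\chi_l$ be the smallest element of $\Sigma$, extended by zero on $\lie s$. Put $\lie n_l=\bigoplus_{a\ge1}\g_{a\chi_l}$ and $D_l=a$ on $\g_{a\chi_l}$. The $\lie n_l$ are commuting nilpotent ideals, and $\g=(\bigoplus_l\lie n_l)\rtimes\lie h$.

Suppose that $G$ is simply connected, so that it splits accordingly. The restrictions of $\rho_l$ and $\Ad|_{\lie h}$ to the radical of $H$ are triangularizable, with diagonal entries of modulus $1$. A product of $n$ such matrices from a bounded set has norm $O(n^{\dim\g})$. As the Levi factor is compact, $\rho_l$ and $\Ad|_{\lie h}$ are polynomially bounded on $H$. In particular the eigenvalues of $\Ad(h)|_{\lie h}$ have modulus $1$, so $H$ has polynomial growth \cite{Gu}.

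If $xh$ is central, with $x\in N$ and $h\in H$, then $x$ commutes with $\exp X$, whence $x=e$. So the decomposition passes to quotients by discrete central subgroups.
\end{proof}

\subsection{Metric estimates}
Let $\pr:G\to H$ be the projection. We have $\di\mu(xh)=\di x\di h$. On $N_l$ fix a symmetric subadditive norm $|\cdot|_l$, homogeneous for the dilations $r^{D_l}$ \cite{HSi}. There is $\theta\in(0,1]$ such that, for $x,y\in N_l$, $h\in H$ and $g=x_1\cdots x_mh$ with $x_l\in N_l$,
\begin{align}
|hxh^{-1}|_l&\le Ce^{\chi_l(h)}(1+|h|)^C|x|_l,\label{eq:conjH}\\
|xyx^{-1}|_l&\le C(|y|_l+|y|_l^\theta|x|_l^{1-\theta}),\label{eq:conjN}\\
1+|g|&\sim1+|h|+\textstyle\sum_l\log(1+|x_l|_l).\label{eq:length}
\end{align}
Indeed, \eqref{eq:conjH} follows from \eqref{eq:action}. By homogeneity it is enough to check \eqref{eq:conjN} when $|x|_l+|y|_l=1$, and then it follows by comparison with a Euclidean norm. To bound the right-hand side of \eqref{eq:length}, write $g$ as a product of $O(1+|g|)$ elements of the unit ball and use \eqref{eq:conjH}. Conversely, by \eqref{eq:conjH}, an element of $H$ of length $O(\log(2+|x_l|_l))$ conjugates $x_l$ into the unit ball.

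\subsection{Heat kernels}
Let $\Delta$ be a sub-Laplacian and $\dist$ its Carnot--Carath\'eodory distance, so $|g|\lesssim\dist(e,g)\lesssim1+|g|$. For a finite measure $\nu$, put $R(\nu)u(g)=\int u(gw)\di\nu(w)$. Then $R(\nu*\nu')=R(\nu)R(\nu')$, and $R(\nu)$ has norm $\|\nu\|$ on $L^1$ and on $L^\infty$. We have $e^{-t\Delta}=R(\gamma_t)$, where $\gamma_t$ is a smooth probability measure, invariant under inversion.

We use two classical facts \cite{VSC,ER}. First, on any connected Lie group there is $Q\le(\dim G)^2$ such that $\mu(B_\dist(e,r))\sim r^Q$ for bounded $r$, and
\begin{equation}\label{eq:local}
|X_{j_1}\cdots X_{j_k}\gamma_t(g)|\le C_kt^{-(Q+k)/2}e^{-c_k\dist(e,g)^2/t}\qquad(0<t\le2,\ k\ge0).
\end{equation}
Second, $\gamma_t^H=\pr_*\gamma_t$ is the heat kernel of the projected sub-Laplacian on $H$. The volume $V(r)$ of the balls of its distance $\dist_H$ satisfies $V(sr)\le Cs^{d_H}V(r)$ for $s\ge1$, with $d_H$ depending only on $H$, and
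\begin{equation}\label{eq:gauss}
\gamma^H_t(h)+\sqrt t\,\textstyle\sum_j|X_j\gamma^H_t(h)|\le CV(\sqrt t)^{-1}e^{-c\dist_H(e,h)^2/t}\qquad(t>0).
\end{equation}

\subsection{Two lemmas on exponentials}

\begin{lem}\label{lem:pert}
Let $T,T'$ belong to a unital Banach algebra. If $\|e^{i\sigma T}\|\le a$ for $|\sigma|\le s$ and $\|T'-T\|\le(2as)^{-1}$, then $\|e^{i\sigma T'}\|\le2a$ for $|\sigma|\le s$.
\end{lem}
\begin{proof}
Use Duhamel's formula $e^{i\sigma T'}=e^{i\sigma T}+i\int_0^\sigma e^{i(\sigma-\tau)T}(T'-T)e^{i\tau T'}\di\tau$.
\end{proof}

The next lemma is Dixmier's argument \cite{Di}. The \emph{row} at $x$ of an operator $T$ is the measure $u\mapsto Tu(x)$.

\begin{lem}\label{lem:dixmier}
Let $T$ be an integral operator with real symmetric kernel on a metric measure space $(Y,d,\mu)$, and suppose that $\sup_x\int|T(x,y)|e^{d(x,y)/r}\di\mu(y)\le a$. Then the row of $e^{isT}$ at $x$ has total variation at most
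\[
2+|s|\,\|T(x,\cdot)\|_2\,\mu(B(x,a|s|r))^{1/2}.
\]
\end{lem}
\begin{proof}
By the spectral theorem, the row of $e^{isT}-I$ has $L^2$ norm at most $|s|\|T(x,\cdot)\|_2$. Apply the Cauchy--Schwarz inequality on the ball. By the power series, the weighted $L^1$ norm of the row is at most $e^{a|s|}$, so its mass outside the ball is at most $1$.
\end{proof}

\section{Polynomial bounds for convolution exponentials}\label{s:dixmier}

\subsection{Products of homogeneous groups}
In this subsection $N=N_1\times\dots\times N_m$ is any product of simply connected nilpotent groups, each with a diagonalizable derivation $D_l$ with eigenvalues in $[1,\infty)$. We use exponential coordinates relative to eigenbases. For $r\in(0,\infty)^m$, let $r^D$ be the automorphism $(r_1^{D_1},\dots,r_m^{D_m})$.

Given a Hilbert space $\mathcal H$, let $\mathcal M=M(N)\hat\otimes B(\mathcal H)$ be the convolution algebra of $B(\mathcal H)$-valued measures that have a Bochner density with respect to some finite measure. It carries the total variation norm. A function $F\in\mathcal M$ is \emph{hermitian} if $F(x^{-1})^*=F(x)$.

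\begin{defi}
Let $\Lambda\ge2$. We say that $F$ is \emph{$(\Lambda,k)$-controlled} if it is the sum of at most $\Lambda$ smooth hermitian functions $F_\alpha$, with radii $r_\alpha\in(0,\infty)^m$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\tilde F_\alpha=(\det r_\alpha^D)\,F_\alpha\circ r_\alpha^D$ is supported in $[-1,1]^{\dim N}$;
\item $\|\partial^\beta\tilde F_\alpha\|_\infty\le\Lambda^{1+|\beta|}$ for $|\beta|\le k$;
\item $r_{\alpha,l}\le e^\Lambda r_{\alpha',l}$ for all $\alpha,\alpha',l$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prp:nil}
There exist $k,M,C$, independent of $\mathcal H$ and $\Lambda$, such that $\|e^{i\sigma F}\|\le C\Lambda^M$ for all $(\Lambda,k)$-controlled $F$ and all $\sigma\in[-1,1]$.
\end{prop}
\begin{proof}
We argue by induction on $\dim N$. If $N$ is trivial, then $e^{i\sigma F}$ is unitary. In general $\|F\|\le C\Lambda^2$, so we may assume that $\Lambda$ is large. Then
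\begin{equation}\label{eq:tail}
\textstyle\sum_{n>\Lambda^3}\|F\|^n/n!\le e^{-\Lambda}.
\end{equation}

Suppose that $N_1$ is nontrivial. Let $Z$ be the coordinate line of a basis vector with the largest eigenvalue $a$ of $D_1$. It is central. The result holds for $\bar N=N/Z$ and for $N'=N_2\times\dots\times N_m$, with exponents $k',M'$, say. We take $k\ge k'$.

Let $\phi$ be a Schwartz function on $Z\cong\RR$ whose Fourier transform equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\phi_j=2^{-j}\phi(2^{-j}\cdot)$, regarded as a central element of $\mathcal M$. The set $\mathcal B=\{b\in\mathcal M:\phi_{-1}*b=b\}$ is a closed ideal. Let $\|U\|_{\mathcal B}\le\|U\|$ be the norm of the operator $b\mapsto U*b$ on $\mathcal B$. Finally put $B=M'+6$.

\emph{Step 1: if $r_{\alpha,1}\le\Lambda^{-B}$ for all $\alpha$, then $\|e^{i\sigma F}\|_{\mathcal B}\le C\Lambda^{M'}$.}
Let $x\mapsto\bar x$ be the projection onto $\bar N$, and $\varsigma:\bar N\to N$ the section with vanishing $Z$-coordinate. The image $\bar F$ of $F$ is $(2\Lambda,k)$-controlled, so $\bar U(\sigma)=e^{i\sigma\bar F}$ has norm at most $C\Lambda^{M'}$. Put $V=\phi_{-1}*\varsigma_*\bar U$. Then $V(0)=\phi_{-1}$ and $V'=iF*V+E$, where
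\[
E=i\phi_{-1}*\big(\varsigma_*(\bar F*\bar U)-F*\varsigma_*\bar U\big).
\]
The two measures in parentheses are the images of $F\otimes\bar U$ under $(x,\bar y)\mapsto\varsigma(\bar x\bar y)$ and $(x,\bar y)\mapsto x\varsigma(\bar y)$. These points differ by an element $z\in Z$ with $|z|\le C(|x_1|_1+|\bar y_1|_1)^a$. Moreover $\|\phi_{-1}*\delta_z-\phi_{-1}\|\le C\min\{1,|z|\}$.

By \eqref{eq:tail}, the mass of $\bar U$ outside $\{|\bar y_1|_1\le C\Lambda^{3-B}\}$ is at most $e^{-\Lambda}$. Hence
\[
\|E\|\le C\Lambda^2(\Lambda^{3-B+M'}+e^{-\Lambda})\le1/2.
\]
The claim follows by taking $\sup_\sigma\|\cdot\|_{\mathcal B}$ in the identity
\[
e^{i\sigma F}*\phi_{-1}=V(\sigma)-\int_0^\sigma e^{i(\sigma-\tau)F}*E(\tau)\di\tau.
\]

\emph{Step 2: if $r_{\alpha,1}\le\Lambda^2$ for all $\alpha$, then $\|e^{i\sigma F}\|_{\mathcal B}\le C\Lambda^{M_1}$, with $M_1$ independent of $k$.}
Write $F=F^0+F^1$, where $F^0$ collects the terms with $r_{\alpha,1}\le\Lambda^{-B}$. Put $U(\sigma)=e^{i\sigma F}$ and $U_0(\sigma)=e^{i\sigma F^0}$. Applying Duhamel's formula once on each side, we write $U(\sigma)$ as $U_0(\sigma)$ plus integrals, over bounded sets of times, of products
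\[
U_0*F^1*U_0\qquad\text{and}\qquad U_0*F^1*U*F^1*U_0.
\]
By Step 1, it suffices to bound $W=F^1*U(\tau)*F^1$ polynomially in $\mathcal M$.

Let the variable in $N_1$ act by convolution on $L^2(N_1;\mathcal H)$. Then $F$ becomes a $(C\Lambda,k)$-controlled function $F^\sharp$ on $N'$, so $\|e^{i\tau F^\sharp}\|\le C\Lambda^{M'}$. For operator-valued functions $f_1,f_2$ and an operator-valued measure $\nu$ on $N_1$, we have
\[
\|f_1*\nu*f_2\|_\infty\le\|f_1\|_2\,\|\nu^\sharp\|_{B(L^2(N_1;\mathcal H))}\,\|f_2\|_2,
\]
as one sees by applying the convolution to a vector of $\mathcal H$ and using the Cauchy--Schwarz inequality. Therefore, with $Q_1=\operatorname{tr}D_1$,
\[
\int_{N'}\sup_{x_1}\|W(x_1,x')\|\di x'\le C\Lambda^{M'}\Big(\int_{N'}\|F^1(\cdot,x')\|_2\di x'\Big)^2\le C\Lambda^{M'+4+BQ_1}.
\]
By \eqref{eq:tail}, the mass of $W$ outside $\{|x_1|_1\le C\Lambda^5\}$ is bounded. So $\|W\|\le C\Lambda^{M'+4+(B+5)Q_1}$, as required.

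\emph{Step 3: the general case.}
Let $A=\sup_{|\sigma|\le1}\|e^{i\sigma F}\|$, which is finite. Dilations of $N_1$ preserve $A$ and the property of being controlled, so we may assume that $e^{-\Lambda}\le r_{\alpha,1}\le1$. With $J=\lceil\Lambda^2\rceil$, write
\[
\delta_e=\phi_J+\sum_{j=-J}^{J-1}(\phi_j-\phi_{j+1})+(\delta_e-\phi_{-J}).
\]
A dilation that shrinks the radii turns $\phi_J$ into $\phi_0\in\mathcal B$. So $\|e^{i\sigma F}*\phi_J\|\le C\Lambda^{M_1}$ by Step 2. Next, $\|F*(\delta_e-\phi_{-J})\|\le C\Lambda^32^{-J}e^{a\Lambda}\le1/4$. Integrating in $\sigma$, we get $\|e^{i\sigma F}*(\delta_e-\phi_{-J})\|\le C+A/4$.

For each remaining term, dilate so that it becomes $b=\phi_0-\phi_1\in\mathcal B$. Split the dilated function as $F'+F''$, where $F''$ collects the terms with $r_{\alpha,1}>\Lambda^2$. Since $b$ is the $k$th derivative of a Schwartz function, $\|b*F''\|\le C_k\Lambda^{2-k}$. Duhamel's formula gives
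\[
e^{i\sigma F}*b=e^{i\sigma F'}*b+i\int_0^\sigma e^{i(\sigma-\tau)F'}*(b*F''*e^{i\tau F})\di\tau,
\]
and the factor in parentheses lies in $\mathcal B$. By Step 2, the norm of this expression is at most $C\Lambda^{M_1}+C_k\Lambda^{M_1+2-k}A$. Summing all contributions,
\[
A\le C\Lambda^{M_1+2}+(1/4+C_k\Lambda^{M_1+4-k})A.
\]
Choose $k\ge M_1+5$. For large $\Lambda$ the last term can be absorbed.
\end{proof}

\subsection{Test functions on $G$}
Let $\|f\|_{C^k}$ be the supremum of the left-invariant derivatives of $f$ of order at most $k$, relative to a fixed basis of $\g$.

\begin{teo}\label{thm:dixmier}
There exist $k$ and $M$, depending only on $G$, with the following property. Let $\Lambda\ge2$, and let $f$ be a smooth function supported in $\{|g|\le\log\Lambda\}$, such that $R(f)$ is self-adjoint and $\|f\|_{C^k}\le\Lambda$. Then $\|e^{if}\|\le\Lambda^M$.
\end{teo}
\begin{proof}
Take $k$ from Proposition \ref{prp:nil}. Since $\|f\|\le\Lambda^C$, there is $n_0\le\Lambda^C$ with $\sum_{n>n_0}\|f\|^n/n!\le1$. Let $\Omega\subset H$ be a ball about $e$, of radius $\Lambda^C$, that contains the projections of all products of at most $n_0$ elements of the support of $f$. Its volume is at most $\Lambda^C$.

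Identify $L^2(G)$ with $L^2(N;L^2(H))$. A change of variables gives $R(f)u(x)=\int_NF(y)u(xy)\di y$, where $F(y)$ is the operator with kernel
\[
F(y)(h,h')=(\det\Ad(h)|_{\lie n})^{-1}f(h^{-1}yh').
\]
Let $F_\Omega$ be obtained by restricting the kernels to $\Omega\times\Omega$. It is hermitian.

Partition $\Omega\times\Omega$ according to the integer parts $n_l$ of $(\chi_l(h)+\chi_l(h'))/2$. This splits $F_\Omega$ into at most $\Lambda^C$ hermitian pieces. On the support of a piece, $|n_l|\le\Lambda^C$ and $|\chi_l(h)-n_l|\le C\log\Lambda$. Assign to it the radii $r_l=e^{n_l}\Lambda^{C_1}$, with $C_1$ large.

By \eqref{eq:action}, the linear map $\Ad(h)^{-1}r^D$ of $\lie n$ has norm at most $\Lambda^{CC_1}$, and its inverse has norm at most $\Lambda^{C-C_1}$. By \eqref{eq:length}, the functions $y\mapsto f(yh'')$, $h''\in H$, are supported in a Euclidean ball of radius $\Lambda^C$, and their Euclidean $C^k$ norms are at most $\Lambda^C$. Fixing $C_1$, we conclude that $F_\Omega$ is $(\Lambda^C,k)$-controlled and that
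\begin{equation}\label{eq:supF}
\int_N\sup_{h,h'}|F_\Omega(y)(h,h')|\di y\le\Lambda^C.
\end{equation}
By Proposition \ref{prp:nil}, $U=-\int_0^1(1-\tau)e^{i\tau F_\Omega}\di\tau$ has norm at most $\Lambda^C$.

Put $f_n(yh)=F_\Omega^{*n}(y)(e,h)$. Then $\|f_n\|\le\|f\|^n$ for all $n$, and $f_n=f^{*n}$ for $n\le n_0$. So $e^{if}-\delta_e-if$ differs by a measure of norm at most $2$ from the function
\[
\sum_{n\ge2}\frac{i^n}{n!}f_n(yh)=(F_\Omega*U*F_\Omega)(y)(e,h).
\]
By \eqref{eq:supF}, the $L^1$ norm of this function is at most $|\Omega|^2\Lambda^C\|U\|\le\Lambda^C$.
\end{proof}

\begin{coro}\label{cor:loss}
There exists $M$, depending only on $G$, such that
\[
\|e^{is\gamma_t}\|\le C(|s|+t+1/t)^M\qquad\forall s\in\RR,\ t\in2^\ZZ.
\]
\end{coro}
\begin{proof}
Let $t\le1$ and $\Lambda=2+|s|+1/t$. Take an inversion-invariant cutoff $0\le\eta\le1$, equal to $1$ on $\{|g|\le\log\Lambda\}$, supported in $\{|g|\le2+\log\Lambda\}$, with $\|\eta\|_{C^k}\le\Lambda^C$. By \eqref{eq:local} and Theorem \ref{thm:dixmier}, $\|e^{i\sigma\eta\gamma_t}\|\le C\Lambda^M$ for $|\sigma|\le|s|$, with $M$ depending only on $G$. By \eqref{eq:local} again, $\|(1-\eta)\gamma_t\|\le C_b\Lambda^{-b}$ for every $b$. So Lemma \ref{lem:pert} applies when $\Lambda$ is large, and the case of bounded $\Lambda$ is trivial.

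If $t>1$, then $t$ is an integer and $\exp(ise^{-t\Delta})=\Phi(e^{-\Delta})$. Here $\Phi(v)$ is $e^{isv^t}$ times a cutoff equal to $1$ on $[0,1]$ and supported in $[-1/2,1+1/t]$. The derivatives of $\Phi$ are polynomially bounded in $s$ and $t$, so Fourier inversion reduces the claim to the case $t=1$.
\end{proof}

\section{The heat semigroup at large times}\label{s:large}

\subsection{Conditional laws}\label{ss:cond}
Let $n\ge2$ be an integer, and let $g_1,g_2,\dots$ be independent random elements with law $\gamma_1$. Suppose that $m\ge1$. Write
\[
G=N_m\rtimes\bar G,\qquad\bar G=(N_1\times\dots\times N_{m-1})\rtimes H,\qquad\chi=\chi_m,
\]
and $g_k=\xi_k\bar g_k$ accordingly. The walk started at $x\bar w_0$, with $x\in N_m$ and $\bar w_0\in\bar G$, is at $xx_k\bar w_k$ at time $k$, where
\begin{equation}\label{eq:walk}
\bar w_k=\bar w_0\bar g_1\cdots\bar g_k,\qquad h_k=\pr(\bar w_k),\qquad x_k=\prod_{j=1}^kh_{j-1}\xi_jh_{j-1}^{-1}.
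\end{equation}
We call $\ell=\max_{0\le k\le n}\chi(h_k)$ the \emph{level} of the path $(\bar w_k)_{k\le n}$.

The process $\chi(h_k)$ is a nondegenerate Brownian motion observed at integer times. The maximum of this Brownian motion on $[0,n]$ has density at most $C/\sqrt n$, and it exceeds $\ell+n^{1/4}$ with probability at most $C/n$. So, for all intervals $I$ and all starting points,
\begin{equation}\label{eq:anti}
\PP(\ell\in I)\le C(|I|+n^{1/4})/\sqrt n.
\end{equation}

Let $q_{\bar g}$ be the conditional density of $\xi_1$ given $\bar g_1=\bar g$. Set
\[
\beta(\bar g)=e^{|\chi(\pr(\bar g))|}+\int|\xi|_m\,q_{\bar g}(\xi)\di\xi+\sum_Y\|Yq_{\bar g}\|_1,
\]
where $Y$ runs over bases of the left-invariant and of the right-invariant fields on $N_m$. Acting in the variable $\xi$ of $g=\xi\bar g$, each $Y$ is a combination of left-invariant fields on $G$ with coefficients $O(e^{C|g|})$. Hence $\EE\beta(\bar g_1)<\infty$, by \eqref{eq:length} and \eqref{eq:local}.

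We call a path \emph{good} if $\beta(\bar g_k)\le n^2$ and $|h_k|\le n^2$ for all $k\le n$. The first requirement fails with probability at most $C/n$, and so does the second if $\bar w_0=e$.

\begin{lem}\label{lem:fibre}
Let $\nu$ be the conditional law of $x_n$ given a good path of level $\ell$. Then, for all $y\in N_m$,
\[
\int|x|_m\di\nu(x)\le n^Ce^\ell,\qquad\|\delta_y*\nu-\nu\|+\|\nu*\delta_y-\nu\|\le n^C(e^{-\ell}|y|_m)^\theta.
\]
\end{lem}
\begin{proof}
We have $\nu=\nu_1*\dots*\nu_n$, where $\nu_k$ is the image of $q_{\bar g_k}$ under conjugation by $h_{k-1}$. By \eqref{eq:conjH}, the first inequality holds for $\nu$ and for all partial products.

Since the path is good, there is $k\in\{1,\dots,n\}$ with $e^{\chi(h_{k-1})}\ge n^{-2}e^\ell$. Left or right translation by $z$ changes $q_{\bar g_k}$ by at most $Cn^2|z|_m$ in norm. So, by \eqref{eq:conjH}, it changes $\nu_k$ by at most $n^Ce^{-\ell}|z|_m$. Thus
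\[
\|\delta_y*\nu-\nu\|\le n^Ce^{-\ell}\int|x^{-1}yx|_m\di(\nu_1*\dots*\nu_{k-1})(x).
\]
We may assume that $|y|_m\le e^\ell$, and then \eqref{eq:conjN} and Jensen's inequality give the bound. For $\nu*\delta_y$, move $y$ across $\nu_{k+1}*\dots*\nu_n$ instead.
\end{proof}

Consequently, if $\nu$ and $\nu'$ come from good paths of levels $\ell$ and $\ell'\le\ell-n^{1/4}$, then
\begin{equation}\label{eq:absorb}
\|\nu'*\nu-\nu\|+\|\nu*\nu'-\nu\|\le\kappa_n,\qquad\text{where }\kappa_n=n^Ce^{-\theta n^{1/4}}.
\end{equation}

\subsection{Killed walks}
In order to argue by induction on $m$, we allow the walk to be killed. For a Borel set $\Omega\subset H$, let
\[
T_\Omega u(g)=\EE\big[u(gg_1\cdots g_n)\,;\ \pr(gg_1\cdots g_k)\in\Omega\text{ for }0\le k\le n\big].
\]
Thus $T_H=R(\gamma_n)$. Operator norms below refer to the space of bounded Borel functions with the supremum norm.

\begin{prop}\label{prp:large}
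There exist $M,\varepsilon>0$, depending only on $H$ and $m$, and a constant $C$ such that $\|e^{i\sigma T_\Omega}\|\le Cs^M$ for all $n$, all $\Omega$, all $s\in[1,n^\varepsilon]$ and all $|\sigma|\le s$.
\end{prop}
\begin{proof}
If $m=0$, then $T_\Omega$ has a nonnegative symmetric kernel, dominated by that of $e^{-n\Delta}$. The result follows from \eqref{eq:gauss} and Lemma \ref{lem:dixmier} with $r=\sqrt n$.

Suppose that the result holds on $\bar G$, for the projected sub-Laplacian, with exponents $M$ and $\bar\varepsilon$. Let $\varepsilon=\min\{\bar\varepsilon,1/(12M+40)\}$. As $\|T_\Omega\|\le1$, we may assume that $s$, and hence $n$, is large.

Let $\Omega_*=\{h:|\chi(h)|<s^2\sqrt n,\ |h|\le n^2\}$. We first reduce to the case $\Omega\subset\Omega_*$. Left translations permute the operators $T_\Omega$, so it is enough to bound their rows at $e$. The walk started at $e$ leaves $\pr^{-1}(\Omega_*)$ within $kn$ steps with probability at most $(2e^{-s^2}+e^{-n})e^{Ck}$. This follows from Doob's inequality for $e^{\pm\chi/\sqrt n}$ and from $\EE e^{|\pr(g_1)|/n}\le e^{C/n}$. Multiplying by $s^k/k!$ and summing, we see that replacing $\Omega$ with $\Omega\cap\Omega_*$ changes the row of $e^{i\sigma T_\Omega}$ at $e$ by at most $1$.

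So let $\Omega\subset\Omega_*$, and put
\[
b_j=(js^{-M-2}-s^2)\sqrt n,\qquad0\le j\le J=\lceil2s^{M+4}\rceil.
\]
For $j\ge1$, let $A_j$ be the event that the path is good, that all $h_k$ lie in $\Omega$, and that $b_{j-1}+n^{1/4}\le\ell<b_j$. These events are disjoint and depend only on the path in $\bar G$. In the notation \eqref{eq:walk}, define
\[
E_ju(x\bar w_0)=\EE[u(xx_n\bar w_n);A_j],\qquad\bar E_ju(x\bar w_0)=\EE[u(x\bar w_n);A_j].
\]
Let $E=\sum_jE_j$ and $S_j=\sum_{l\le j}\bar E_l$. Let $\bar T_j$ be the operator $T_{\Omega\cap\{\chi<b_j\}}$ of the group $\bar G$, acting in the variable $\bar w_0$ only. By \eqref{eq:anti} and the choice of $\varepsilon$,
\begin{equation}\label{eq:errors}
\|E_j\|\le Cs^{-M-2},\qquad\|S_j-\bar T_j\|+\|E-T_\Omega\|\le CJn^{-1/4}\le Cs^{-2M-6}.
\end{equation}
The inductive hypothesis for $\bar T_{j-1}$ and Lemma \ref{lem:pert} now give
\begin{equation}\label{eq:blocks}
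\|e^{i\sigma(S_{j-1}+E_j)}\|+\|e^{i\sigma S_{j-1}}\|\le Cs^M\qquad(|\sigma|\le s).
\end{equation}

We claim that, for all $k\ge1$,
\begin{equation}\label{eq:words}
\Big\|E^k-\sum_{j=1}^J\big((S_{j-1}+E_j)^k-S_{j-1}^k\big)\Big\|\le k\kappa_n.
\end{equation}
Expand $E^k$ into words $E_{j_1}\cdots E_{j_k}$. The sum in \eqref{eq:words} is obtained by replacing, in each word, every letter $E_l$ whose index is not maximal with $\bar E_l$.

Condition on a path of $kn$ steps in $\bar G$, cut into $k$ blocks of $n$ steps. This path contributes to at most one word. The corresponding increment in $N_m$ has law $\nu^{(1)}*\dots*\nu^{(k)}$, with one factor as in Lemma \ref{lem:fibre} for each block. The replacement deletes the factors whose index is not maximal. They can be deleted one at a time, always choosing one that is adjacent to a factor of maximal index. By \eqref{eq:absorb}, each deletion costs at most $\kappa_n$. Taking expectations proves \eqref{eq:words}.

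Summing the exponential series and using \eqref{eq:blocks}, we get
\[
\|e^{i\sigma E}\|\le1+CJs^M+se^s\kappa_n\le Cs^{2M+4}\qquad(|\sigma|\le s),
\]
since $s\le n^{1/40}$. By \eqref{eq:errors} and Lemma \ref{lem:pert}, the same bound holds for $e^{i\sigma T_\Omega}$.
\end{proof}

\subsection{$L^1$ estimates for the heat kernel}

\begin{prop}\label{prp:heat}
For all $t>0$ and $g\in G$,
\[
\int\dist(e,w)\di\gamma_t(w)\le C\sqrt t,\qquad\|\delta_g*\gamma_t-\gamma_t\|\le C\big(\dist(e,g)/\sqrt t\big)^{1/2}.
\]
\end{prop}
\begin{proof}
By inversion, $\|\delta_g*\gamma_t-\gamma_t\|=\|\gamma_t(\cdot\,g)-\gamma_t\|_1\le\dist(e,g)\sum_j\|X_j\gamma_t\|_1$. So \eqref{eq:local} settles the case $t\le2$. In the same way \eqref{eq:gauss} gives
\begin{equation}\label{eq:lipH}
\|\delta_h*\gamma_t^H-\gamma^H_t\|\le C(1+|h|)/\sqrt t\qquad(h\in H,\ t>0).
\end{equation}

For the first estimate it remains to consider integer times $t=n$. Start the walk at $e$. By \eqref{eq:conjH} and \eqref{eq:walk},
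\[
1+|x_n|_m\le Ce^\ell\Big(1+\sum_{k=1}^n(1+|h_{k-1}|)^C|\xi_k|_m\Big).
\]
By Jensen's inequality, $\EE\log(1+|x_n|_m)\le\EE\ell+C\log n\le C\sqrt n$. The same holds for the other factors $N_l$, and $\EE|h_n|\le C\sqrt n$ by \eqref{eq:gauss}. Now apply \eqref{eq:length}.

For the second estimate, let $y\in N_m$. Use Lemma \ref{lem:fibre} on the good paths with $\ell\ge\log(1+|y|_m)+n^{1/4}$, and \eqref{eq:anti} to bound the probability of the other paths. This gives
\[
\|\delta_y*\gamma_n-\gamma_n\|\le C(\log(1+|y|_m)+n^{1/4})/\sqrt n.
\]
Again the same holds for every $N_l$. Writing $w=\pr(w)y_1\cdots y_m$ and applying \eqref{eq:length} to $w^{-1}$, we obtain
\begin{equation}\label{eq:forget}
\|\delta_w*\gamma_n-\delta_{\pr(w)}*\gamma_n\|\le C(|w|+n^{1/4})/\sqrt n\qquad\forall w\in G.
\end{equation}

Suppose that $r=1+|g|\le\sqrt t/4$. Write $t=t'+n$, with $n$ an integer and $r\sqrt t\le t'\le r\sqrt t+1$. Integrate \eqref{eq:forget} against $\delta_g*\gamma_{t'}$ and against $\gamma_{t'}$. By the first estimate and \eqref{eq:lipH},
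\begin{equation}\label{eq:holder}
\|\delta_g*\gamma_t-\gamma_t\|\le\frac{Cr}{\sqrt{t'}}+C\,\frac{r+\sqrt{t'}+t^{1/4}}{\sqrt t}\le C\Big(\frac{1+|g|}{\sqrt t}\Big)^{1/2}.
\end{equation}
The final bound is trivial if $r>\sqrt t/4$. This settles the case $|g|\ge1$.

If $|g|\le1$ and $t\ge2$, then $\nu=\delta_g*\gamma_1-\gamma_1$ has integral zero, and $\int(1+|w|)\di|\nu|(w)\le C|g|$ by \eqref{eq:local}. Hence \eqref{eq:holder} gives $\|\nu*\gamma_{t-1}\|\le C|g|t^{-1/4}$, which suffices.
\end{proof}

\section{The multiplier theorem}\label{s:theorem}

Every connected amenable Lie group has the \CZ\ property \cite[Theorem 1.2]{H18}. Combined with \cite[Theorem 1.2]{HS}, this gives the following criterion.

\begin{teo}[Hebisch, Hebisch--Steger]\label{thm:CZ}
Let $G$ be a connected amenable Lie group. Let $T=\sum_{j\in\ZZ}T_j$ converge strongly on $L^2(G)$, where the $T_j$ have integral kernels $K_j$. Suppose that there are $B,b>0$ such that, for all $j\in\ZZ$ and $y,z\in G$,
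\begin{gather*}
\int|K_j(x,y)|(1+2^{j/2}\dist(x,y))\di\mu(x)\le B,\\
\int|K_j(x,y)-K_j(x,z)|\di\mu(x)\le B(2^{j/2}\dist(y,z))^b.
\end{gather*}
Then $T$ is of weak type $(1,1)$ and bounded on $L^p(G)$ for $1<p\le2$, with norms controlled by $B+\|T\|_{2\to2}$.
\end{teo}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove \eqref{eq:goal}. If $t\le1$ and $|s|\le t^{-1/2}$, it follows from \eqref{eq:local} and Lemma \ref{lem:dixmier}, with $x=e$ and $r=\sqrt t$. If $t\ge2$ and $|s|\le t^\varepsilon$, it follows from Proposition \ref{prp:large}. In the remaining cases $t+1/t$ is bounded by a power of $1+|s|$, and Corollary \ref{cor:loss} applies. The exponent $M$ depends only on $G$.

Let $T=R(\gamma_t)$, with $t\in2^\ZZ$, and let $\omega$ be the operator of multiplication by $\min\{\dist(e,\cdot),n\}$. By Proposition \ref{prp:heat}, $\|[\omega,T]\|\le C\sqrt t$. Take the row at $e$ in the identity
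\[
[\omega,e^{isT}]=i\int_0^se^{i\tau T}[\omega,T]e^{i(s-\tau)T}\di\tau
\]
and let $n\to\infty$. Together with \eqref{eq:goal}, this gives
\[
\int(1+\dist(e,g)/\sqrt t)\di|e^{is\gamma_t}|(g)\le C(1+|s|)^{2M+1}.
\]

Let $S=2M+2$. If $F$ is supported in $[-4,4]$, then $F(t\Delta)=\Phi(e^{-t\Delta})$, where $\Phi(v)=F(-\log v)$ and $\|\Phi\|_{H^S}\lesssim\|F\|_{H^S}$. By Fourier inversion, $F(t\Delta)=R(\nu_{F,t})$, where
\begin{equation}\label{eq:weighted}
\int(1+\dist(e,g)/\sqrt t)\di|\nu_{F,t}|(g)\le C\|F\|_{H^S}.
\end{equation}
This proves (ii) for $t\in2^\ZZ$, and the general case follows by dilating $F$. Moreover $\nu_{F,t}=\gamma_t*\nu_{\tilde F,t}$, with $\tilde F(\lambda)=e^\lambda F(\lambda)$. So Proposition \ref{prp:heat} yields
\begin{equation}\label{eq:smooth}
\|\delta_y*\nu_{F,t}-\delta_z*\nu_{F,t}\|\le C\|F\|_{H^S}(\dist(y,z)/\sqrt t)^{1/2}.
\end{equation}

Now let $\|F\|_{(S)}<\infty$, and put $F_j=F(2^j\cdot)\psi$. Then $F(\Delta)=F(0)\Pi+\sum_jF_j(2^{-j}\Delta)$. The projection $\Pi$ onto $\ker\Delta$ is the averaging operator if $G$ is compact, and zero otherwise. The integral kernel of $F_j(2^{-j}\Delta)$ is symmetric, and its row at $y$ is $\delta_y*\nu_{F_j,2^{-j}}$. Thus \eqref{eq:weighted} and \eqref{eq:smooth} are the hypotheses of Theorem \ref{thm:CZ}. Part (i) follows, by duality when $p>2$.
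\end{proof}

\section{Necessity of condition \SU}\label{s:converse}

In this section we prove Theorem \ref{thm:converse}.

Suppose first that $G$ is not amenable. The $L^2$ spectrum of any sub-Laplacian on $G\times\HH^4$ then has a positive minimum $\lambda_*$. A \MH\ calculus on $L^p$ would give $\|e^{-n\Delta}\|_{p\to p}\le C_pe^{-n\lambda_*/4}$. However, half of the mass of $\gamma_{n+1}=e^{-n\Delta}\gamma_1$ lies in a ball of radius $Cn$, so $\|\gamma_{n+1}\|_p\ge\frac12e^{-Cn(1-1/p)}$. For $p$ close to $1$ this is a contradiction.

From now on $G$ is amenable, $p\ne2$, and $X\in\g$ violates \SU. Write $\g^\pm=\g^\pm(X)$, and let $\g=\bigoplus_{a\in\RR}\g_a$ be the gradation by the real parts of the eigenvalues of $\ad X$.

\subsection{Algebraic reduction}\label{ss:alg}
Factor out an ideal that is maximal among those not containing $[\g^+,\g^-]$, and keep the notation $G$, $\g$ for the quotient. Every nonzero ideal now contains the ideal $\lie i\ne0$ generated by $[\g^+,\g^-]$. In particular $\lie i$ is irreducible.

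Let $\lie r$ be the radical. The algebra $\g/[\g,\lie r]$ is the sum of its centre and a compact semisimple algebra, and $[\g,\lie r]$ acts trivially on irreducible modules. It follows that $\g^\pm$ and $\lie i$ lie in the nilpotent ideal $[\g,\lie r]$, that $\lie i$ is central in this ideal, and that $\lie i\subset\g_{a_0}$ for a single $a_0$. Changing the sign of $X$ if necessary, we assume that $a_0\ge0$.

By the Jacobi identity, $[\g^\mp,[\g^\pm,\g^\pm]]=0$. So $[\g^-,\g^-]$ and $[\g^+,\g^+]\cap\bigoplus_{a>a_0}\g_a$ are ideals. They do not contain $\lie i$, whence
\begin{equation}\label{eq:brackets}
[\g^-,\g^-]=0,\qquad[\g^+,\g^+]\subset\textstyle\bigoplus_{0<a\le a_0}\g_a,\qquad[\g^+,\g^-]\subset\lie i\subset\g_{a_0}.
\end{equation}

Fix the largest $a>0$ with $[\g_a,\g^-]\ne0$, and put $b=a-a_0>0$. Choose $\lambda_0\in\lie i^*$ not vanishing on $[\g_a,\g_{-b}]$. Write
\[
\g_a=\lie v\oplus\lie v',\qquad\lie v'=\{Y\in\g_a:\lambda_0([Y,\g_{-b}])=0\},\qquad d=\dim\lie v\ge1.
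\]
By \eqref{eq:brackets}, $\lie p=\g_{-b}\oplus\lie i$ is an abelian ideal, $\lie v$ is abelian, and
\[
\lie m=\lie v'+\lie i+\textstyle\sum_{a'\notin\{0,a,-b\}}\g_{a'}
\]
is a nilpotent subalgebra with $[\lie m,\lie v]=0$ and $[\lie m,\g_{-b}]\subset\ker\lambda_0$. Let $\lie m'$ be a graded complement of $\lie i$ in $\lie m$, and $\lie w$ a complement of $\lie i\cap\g_0$ in $\g_0$. Then $\g=\lie p\oplus\lie v\oplus\lie m'\oplus\lie w$.

Let $\lambda$ be a positive multiple of $\lambda_0$, extended by zero on $\g_{-b}$, and let $P=\exp\lie p$. Consider the functions $\varphi$ on $G$ with $\varphi(\exp(Y)g)=e^{i\lambda(Y)}\varphi(g)$ for all $Y\in\lie p$. Right translations act on them, isometrically for the norm of $L^p(G/P)$. We use the coordinates
\[
\exp x\,\exp y\,\exp w,\qquad x\in\lie v,\quad y\in\lie m',\quad w\in\lie w\text{ small}.
\]
In these coordinates the right Haar measure of $G/P$ has a smooth positive density depending only on $w$, and $\g$ acts as follows.

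An element of $\g_0$ acts as a smooth vector field in $w$, plus a term $i\lambda(Z(w))$ with $Z$ smooth. An element $Y\in\g^\pm$ acts as $\sigma(e^{\ad w}Y)$, where:
\begin{itemize}
\item for $Y\in\lie v$, $\sigma(Y)$ is the derivative $\partial_Y$ in $x$;
\item for $Y\in\g_{-b}$, $\sigma(Y)$ is multiplication by $i\lambda([x,Y])$;
\item for $Y\in\lie m$, one forms the Campbell--Hausdorff expression $Y+\frac12[y,Y]+\cdots$, and $\sigma(Y)$ is the derivative in $y$ along its $\lie m'$-component, plus $i\lambda$ of its $\lie i$-component.
\end{itemize}

\subsection{The sub-Laplacian and its rescaling}
Let $(V_j)$ be a graded basis of $\g$, and let $A_k,B_k$ generate the $k$th factor of $\HH^4$. Put
\[
\Delta=-\sum_{k=1}^4\big((A_k+X)^2+B_k^2\big)-\sum_jV_j^2.
\]
On the original group, we lift the $V_j$ and add to them a basis of the ideal that was factored out. The added fields act trivially in what follows.

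Let $n$ be a large parameter, let $\epsilon$ be the sign of $1/p-1/2$, and set
\begin{gather*}
\hbar=e^{-\sqrt n},\qquad\lambda=\hbar^{-9}e^{-(a+b)n^2}\lambda_0,\\
u_+(\tau)=n^2+\epsilon bn\sin\tau,\qquad u_-(\tau)=-n^2+\epsilon an\sin\tau,\\
u(\tau,\vartheta)=\tfrac12(u_++u_-)+\tfrac12(u_+-u_-)\cos\vartheta,
\end{gather*}
for $\tau\in[0,1]$ and $\vartheta\in\RR/2\pi\ZZ$. Note that $au_+-bu_-=(a+b)n^2$, and that $|u|\le\bar u$, where $\bar u=n^2+(a+b)n$. The time $t\in[0,\hbar^8]$ will enter through $\tau=\hbar^{-8}t$ and $\vartheta=\hbar^{-10}t$. As a function of $t$, $u$ is a trigonometric polynomial with the four frequencies
\[
(\omega_1,\dots,\omega_4)=(\hbar^{-8},\ \hbar^{-10}-\hbar^{-8},\ \hbar^{-10},\ \hbar^{-10}+\hbar^{-8}).
\]

Let $\HH^4$ act unitarily on $L^2(\RR^4)$ by $A_k\mapsto i\sqrt{\omega_k/2}\,q_k$ and $B_k\mapsto\sqrt{\omega_k/2}\,\partial_{q_k}$. Combining this with Subsection \ref{ss:alg}, we get an isometric representation $\pi$ of $G\times\HH^4$ on a space $\mathcal X\cong L^p(G/P;L^2(\RR^4))$. In it $\Delta$ acts as
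\[
\mathcal L=\mathcal O-i\sum_k\sqrt{2\omega_k}\,q_kX-4X^2-\sum_jV_j^2,\qquad\mathcal O=\sum_k\frac{\omega_k}2(q_k^2-\partial_{q_k}^2).
\]

Let $\mathcal U(t)=e^{-it\mathcal O}\mathcal W$, where $\mathcal W$ is a phase-space translation of $L^2(\RR^4)$. Then
\[
\mathcal U(t)^{-1}q_k\,\mathcal U(t)=q_k(t)+\alpha_k\cos\omega_kt+\beta_k\sin\omega_kt,
\]
where $q_k(t)=q_k\cos\omega_kt-i\sin(\omega_kt)\partial_{q_k}$, and the real numbers $\alpha_k,\beta_k$ are at our disposal. Choose them so that $\sum_k\sqrt{2\omega_k}(\alpha_k\cos\omega_kt+\beta_k\sin\omega_kt)=\mathrm du/\mathrm dt$. The isometries $\mathcal V(t)=\mathcal U(t)\pi(\exp(-uX))$ then satisfy
\begin{gather*}
\hbar^8\,\mathcal V(t)^{-1}(i\partial_t-\mathcal L)\mathcal V(t)=i\hbar^8\partial_t-\mathcal L',\\
\mathcal L'=-\sum_j(\hbar^4e^{u\ad X}V_j)^2-4\hbar^8X^2-i\hbar^8\sum_k\sqrt{2\omega_k}\,q_k(t)X.
\end{gather*}
We regard $\mathcal L'$ as a function of $(\tau,\vartheta)$, and rescale the variables by
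\[
x=r(\tau)x',\quad r=\hbar^{9/2}e^{au_+};\qquad y=e^{|a'|\bar u}y'\ \text{ on }\lie m'\cap\g_{a'};\qquad w=\hbar^2w'.
\]

Call a family of functions $v(\tau,\vartheta,x',y',w',q)$, indexed by $n$, \emph{moderate} if it is supported in $\{|w'|\le1\}$ and each Schwartz seminorm of each $\partial_\tau^j\partial_\vartheta^kv$ is $O(n^C)$. Call a family of differential operators in $(x',y',w',q)$ \emph{moderate} if it has bounded order and its coefficients are polynomials of bounded degree in $(x',y',q)$, whose coefficients have each derivative in $(\tau,\vartheta,w')$ of size $O(n^C)$ for $|w'|\le1$. Such operators preserve moderate functions.

\begin{lem}\label{lem:rescale}
We have $\mathcal L'=\hbar^{-1}\mathcal H+\hbar\mathcal P$, where $\mathcal H$ and $\mathcal P$ are moderate and $\mathcal H$ is a symmetric operator in $x'$ alone. The mean of $\mathcal H$ in $\vartheta$ is
\[
\bar{\mathcal H}(\tau)=-\langle\mathcal A(\tau)\partial_{x'},\partial_{x'}\rangle+\langle\mathcal B(\tau)x',x'\rangle,
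\]
with real symmetric matrices $\mathcal A,\mathcal B\ge n^{-C}$.
\end{lem}
\begin{proof}
On $\g_{a'}$, the map $e^{-a'u}e^{u\ad X}$ and its inverse are $O(n^C)$. For $V\in\g_0$, the operator $\hbar^2V$ is moderate. Since $\hbar^8\sqrt{\omega_k}\le2\hbar^3$, the last two terms of $\mathcal L'$ and the terms with $V_j\in\g_0$ can be put into $\hbar\mathcal P$.

We next check that $e^{|a'|\bar u}\sigma(Y)$ is moderate for $Y\in\lie m\cap\g_{a'}$, $a'\ne0$. Each of its terms comes from an iterated bracket of elements of weights $a_1,\dots,a_k$, and carries the factor $e^{\bar u\sum|a_j|}$. By \eqref{eq:brackets}, the $\lie m'$-component vanishes unless all $a_j$ have the same sign, and then the rescaling of $y$ cancels the factor. By \eqref{eq:brackets} and the maximality of $a$, the $\lie i$-component vanishes unless $\sum|a_j|<a+b$, and then $|\lambda|e^{\bar u\sum|a_j|}\le1$ for large $n$. So the terms with $V_j\notin\g_a\cup\g_{-b}$ can all be put into $\hbar\mathcal P$.

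If $V_j\in\g_a$, let $Y_j$ be the $\lie v$-component of $e^{-au_+}e^{u\ad X}V_j$. If $V_j\in\g_{-b}$, let $Y_j=e^{bu_-}e^{u\ad X}V_j$. Since $u_-\le u\le u_+$, these vectors and their derivatives are $O(n^C)$. By the choice of $r$ and $\lambda$, and since $e^{\ad w}=I+O(\hbar^2)$, the operator $\hbar^4e^{u\ad X}V_j$ equals
\[
\hbar^{-1/2}(\partial_{Y_j}+\hbar^2\mathcal P_j)\qquad\text{or}\qquad\hbar^{-1/2}(i\lambda_0([x',Y_j])+\hbar^2\mathcal P_j)
\]
respectively. Here $\mathcal P_j$ is moderate and $\partial_{Y_j}$ acts in $x'$. So we take
\[
\mathcal H=-\sum_{V_j\in\g_a}\partial_{Y_j}^2+\sum_{V_j\in\g_{-b}}\lambda_0([x',Y_j])^2.
\]
The lower bounds hold because $u\ge u_+-C$ for $|\vartheta|\le1/n$, because $u\le u_-+C$ for $|\vartheta-\pi|\le1/n$, and because $\lie v\cap\lie v'=0$.
\end{proof}

\subsection{Approximate solutions}
Let $E(\tau)$ be the lowest eigenvalue of $\bar{\mathcal H}(\tau)$ and $\phi(\tau,x')$ its positive normalized eigenfunction. It is a multiple of $e^{-\langle\Gamma x',x'\rangle/2}$, where $\Gamma>0$ solves $\Gamma\mathcal A\Gamma=\mathcal B$. Hence $E$ and $\phi$ satisfy moderate bounds.

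A linear change of $x'$, of norm and inverse norm $O(n^C)$, turns $\bar{\mathcal H}$ into $\sum_j\mu_j(x_j'^2-\partial_j^2)$ with $\mu_j\ge n^{-C}$. Hermite expansions then show that, if $f$ is moderate and orthogonal to $\phi$ in $x'$, so is the solution $v\perp\phi$ of $(\bar{\mathcal H}-E)v=f$. Derivatives in $\tau$ are estimated by differentiating this equation and the orthogonality relation.

We look for solutions of $i\partial_t\Psi=\mathcal L\Psi$ of the form
\[
\Psi(t)=\mathcal V(t)\Big[r(\tau)^{-d/2}\exp\Big(-\frac i\hbar\int_0^\tau E\Big)\,v(\tau,\vartheta,x',y',w',q)\Big],\qquad v=\sum_{k=0}^K\hbar^kv_k.
\]
Let $\mathcal K=i(r'/r)(x'\cdot\partial_{x'}+d/2)$, which is symmetric and moderate. By Lemma \ref{lem:rescale}, the equation to be solved is
\[
\big(i\hbar^{-2}\partial_\vartheta-\hbar^{-1}(\mathcal H-E)+i\partial_\tau-\mathcal K-\hbar\mathcal P\big)v=0.
\]
It holds up to $\hbar^{K-1}$ times a moderate function, provided that the $v_k$ are moderate and satisfy
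\begin{equation}\tag{$e_k$}
i\partial_\vartheta v_k=(\mathcal H-E)v_{k-1}-(i\partial_\tau-\mathcal K)v_{k-2}+\mathcal Pv_{k-3},
\end{equation}
where $v_k=0$ for $k<0$.

\begin{lem}
The equations $(e_k)$, $k\ge0$, have moderate solutions with $|v_0|=\phi\,\zeta$, where $\zeta(y',w',q)\ge0$ is a fixed nonzero test function supported in $\{|w'|\le1\}$.
\end{lem}
\begin{proof}
Suppose that $v_0,\dots,v_{k-1}$ have been found, and that the following two conditions hold.
\begin{enumerate}[label=(\alph*)]
\item The right-hand side of $(e_k)$ has mean zero in $\vartheta$. Let $\tilde v_k$ denote the solution of $(e_k)$ with mean zero.
\item If $v_k=\tilde v_k$, then the mean of the right-hand side of $(e_{k+1})$ is orthogonal to $\phi$ in $x'$.
\end{enumerate}
Both are trivial for $k=0$. By (b) we can invert $\bar{\mathcal H}-E$ and find a moderate $v_k^\perp$, independent of $\vartheta$, such that (a) holds at stage $k+1$ for
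\[
v_k=\tilde v_k+v_k^\perp+c_k(\tau,y',w',q)\phi,
\]
whatever $c_k$ is. The function $\tilde v_{k+1}$ depends on $c_k$ through the term $c_k(i\partial_\vartheta)^{-1}(\mathcal H-E)\phi$. So condition (b) at stage $k+1$ reads $i\partial_\tau c_k=\kappa(\tau)c_k+f_k$, where $f_k$ is a known moderate function, $f_0=0$, and
\[
\kappa=\frac1{2\pi}\int_0^{2\pi}\langle(i\partial_\vartheta)^{-1}(\mathcal H-E)\phi,(\mathcal H-E)\phi\rangle\di\vartheta-\langle(i\partial_\tau-\mathcal K)\phi,\phi\rangle.
\]
This scalar is real, because $(i\partial_\vartheta)^{-1}$ and $\mathcal K$ are symmetric and $\|\phi\|_2=1$. Its derivatives are $O(n^C)$. Hence the solution $c_k$ with initial value $\zeta$ if $k=0$, and $0$ otherwise, is moderate. Moreover $|c_0|=\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse} for amenable $G$]
Undoing the rescaling multiplies $L^p$ norms by $\Theta(\tau)=C_nr(\tau)^{d(1/p-1/2)}$, where the factor $r^{-d/2}$ is included and $C_n$ does not depend on $\tau$. By the choice of $\epsilon$, the function $\Theta$ is increasing and $\Theta(0)\le e^{-cn}\Theta(1)$.

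Each $\Psi(t)$ is a smooth vector of $\pi$. Note that $\omega_k(1+\alpha_k^2+\beta_k^2)\le n^C\hbar^{-20}$. So, for fixed $K$ and large $n$, we have in the norm of $\mathcal X$
\begin{equation}\label{eq:quasi}
n^{-C}\Theta\le\|\Psi\|\le n^C\Theta,\qquad\|\mathcal L\Psi\|\le\hbar^{-21}\Theta,\qquad\|(i\partial_t-\mathcal L)\Psi\|\le\hbar^{K-10}\Theta.
\end{equation}

The heat kernel of $\Delta$ extends to a holomorphic family $\gamma_z\in L^1$, $\Re z>0$, and $\pi(\gamma_z)$ is a holomorphic semigroup whose generator is $-\mathcal L$ on smooth vectors \cite{ER}. On an amenable group, the transference principle \cite{CW} gives $\|\pi(\nu)\|\le\|R(\nu)\|_{p\to p}$ for all finite measures $\nu$ and all strongly continuous isometric representations on closed subspaces of $L^p$ spaces. This applies to $\mathcal X$, since a Hilbert space embeds isometrically in $L^p$.

Suppose that $\Delta$ has a \MH\ calculus of order $S$ on $L^p$. Then $\|\pi(\gamma_z)\|\le C(|z|/\Re z)^S$, uniformly in $n$. Put $T=\hbar^8$ and $\eta=\hbar^{22}$. Integrating the derivative of $t\mapsto\pi(\gamma_{\eta+i(T-t)})\Psi(t)$ over $[0,T]$, and using \eqref{eq:quasi}, we obtain
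\[
\|\pi(\gamma_\eta)\Psi(T)\|\le C\hbar^{-22S}(n^Ce^{-cn}+\hbar^{K-10})\,\Theta(1).
\]
On the other hand,
\[
\|\pi(\gamma_\eta)\Psi(T)\|\ge\|\Psi(T)\|-\eta\|\mathcal L\Psi(T)\|\ge(n^{-C}-\hbar)\,\Theta(1).
\]
Choose $K>22S+10$. Since $\hbar=e^{-\sqrt n}$, the two inequalities are incompatible for large $n$.
\end{proof}

\end{document}
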